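\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\eps}{\varepsilon}

\title[Codings of complexity $2n+1$]{Natural Codings of Complexity $2n+1$ for All Minimal Translations of the Two-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every minimal translation of the two-dimensional torus has a natural coding of factor complexity $2n+1$, the smallest possible. For almost every translation, this is a theorem of Pytheas Fogg and No\^us and of Berth\'e, Steiner, and Thuswaldner. Our codings are $C$-letter-balanced for an absolute constant $C$.
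\end{abstract}

\maketitle

\section{Introduction}

An irrational rotation of the circle is an exchange of two intervals. Its itineraries are \textit{Sturmian} words, which have $n+1$ factors of length $n$ \cite{MH}. This paper is about the corresponding statement for the torus $\T^2=\R^2/\Z^2$.

Let $X\subset\{1,2,3\}^{\Z}$ be a subshift, with shift map $T$. We call $X$ a \textit{natural coding} of the translation by $\alpha$ if there are vectors $t_1,t_2,t_3\in\alpha+\Z^2$ and a continuous map $\Phi:X\to\R^2$ with the following properties.
\begin{enumerate}
\item We have $\Phi(Tx)=\Phi(x)+t_{x_0}$ for all $x\in X$.
\item Each set $R_i:=\Phi(\{x:x_0=i\})$ is the closure of its interior and has a boundary of measure zero. The sets $R_i+k$, for $i\in\{1,2,3\}$ and $k\in\Z^2$, cover the plane and have disjoint interiors.
\item Almost every point of $\T^2$ has exactly one preimage under $\Phi \bmod \Z^2$.
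\end{enumerate}
The translation is then an exchange of three pieces of a compact fundamental domain, and $X$ consists of itineraries. If the translation is minimal, then (3) implies that $X$ is uniquely ergodic and measurably conjugate to it.

B\'edaride and Bertazzon showed that a coding of a minimal translation of $\T^2$ by an exchange of pieces has at least $2n+1$ factors of length $n$ \cite{BB}. We show that this bound is always attained.

\begin{thm}\label{thm:main}
Every minimal translation of $\T^2$ has a natural coding by a minimal subshift with exactly $2n+1$ factors of length $n$ for every $n\geq0$.
\end{thm}

\subsection{Words and substitutions}
Our alphabet is $\{1,2,3\}$, and $F$ is the free group on it. We write $[i,j]=iji^{-1}j^{-1}$. The vector $\ab(u)\in\Z^3$ counts the letters of a word $u$, with signs if $u\in F$. The standard basis of $\R^3$ is $e_1,e_2,e_3$, its sum is $\one$, and $\|\cdot\|$ is the maximum norm. The \textit{complexity} $p(n)$ of a subshift is its number of factors of length $n$. A subshift is \textit{$C$-letter-balanced} if $\|\ab(u)-\ab(v)\|\leq C$ whenever $u,v$ are factors of equal length.

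We write a substitution as the triple $\sigma=(\sigma(1),\sigma(2),\sigma(3))$. Its matrix $M_\sigma$ has columns $\ab(\sigma(i))$. Given a sequence $(\sigma_n)_{n\geq0}$, put $\sigma_{[n,m)}=\sigma_n\circ\cdots\circ\sigma_{m-1}$, with matrix $M_{[n,m)}$. Let $X_n$ be the set of bi-infinite words each of whose factors occurs in some $\sigma_{[n,m)}(i)$. The sequence is \textit{primitive} if for each $n$ some $M_{[n,m)}$ is positive. In that case each $X_n$ is minimal and consists of the shifts of the words in $\sigma_n(X_{n+1})$; see \cite{BD}.

\subsection{History and motivation}
In 1982, Rauzy proved that the Tribonacci word codes a translation of $\T^2$ \cite{Rauzy}. Arnoux and Rauzy then introduced a family of words of complexity $2n+1$, which were expected to behave in the same way \cite{AR}. Their frequency vectors form a null set \cite{AS}, and Cassaigne, Ferenczi, and Zamboni found members of the family that are unbalanced \cite{CFZ}. Such words cannot be natural codings in the sense above. Billiards in the cube do provide codings of all translations, but their complexity is in general quadratic \cite{AMST}.

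Cassaigne's continued fraction algorithm produces a word of complexity $2n+1$ for every rationally independent frequency vector. Cassaigne, Labb\'e, and Leroy proved that almost all of these words are balanced \cite{CLL}. Pytheas Fogg and No\^us \cite{PFN} and, independently, Berth\'e, Steiner, and Thuswaldner \cite{BST} proved that almost all of them are natural codings. To our knowledge, these are the strongest earlier results toward Theorem~\ref{thm:main}. They rest on the negativity of a Lyapunov exponent, and so they leave out a null set of translations. The exceptions cannot be removed for this algorithm, since some of its words are unbalanced \cite{Andrieu}.

\subsection{Our methods}
The main step is to obtain balance at every level of desubstitution, with a single constant.

\begin{thm}\label{thm:balance}
There is an absolute constant $C$ with the following property. Let $\ell\in\R^3$ have positive, rationally independent entries with sum $1$. Then there is a primitive sequence of substitutions such that $X_0$ has letter frequencies $\ell$ and complexity $2n+1$, and every $X_m$ is $C$-letter-balanced.
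\end{thm}

The general idea of tracking discrepancy under desubstitution was suggested by Bowley's work on Arnoux--Rauzy words with bounded weak partial quotients \cite{Bowley}, which extends \cite{BCS}. Bowley follows a supposed excess of discrepancy through successive desubstitutions. A control lemma shows that the excess can survive only by enlarging a set of ``big'' letters, and this ends in a contradiction. Our argument in \S\ref{sec:control} has a similar shape, although no statement from \cite{Bowley} is needed.

There are two differences. First, we choose the substitutions as we go. To Cassaigne's moves we add a nearest-integer Jacobi--Perron move, and we show that any mixture of these keeps the complexity at most $2n+1$. Second, the quantity we follow is a weighted length $\Omega$ of desubstituted elements of $F$. It never increases, and it bounds both the discrepancy and the size of the boundaries of the sets $R_i$. Our control lemma (Lemma~\ref{lem:control}) says that $\Omega$ can always be cut by a fixed factor at bounded cost.

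Several other ingredients have earlier sources. The flips of \S\ref{sec:identities} are train track splittings \cite{PH}, which on words amount to the evolution of Rauzy graphs; compare \cite{AR,GLL}. The link between Rauzy fractal boundaries and inverse automorphisms appears in \cite{SAI,Ei}, and Lemma~\ref{lem:duality} is a form of it. The expectation that the inverse should grow more slowly than the substitution comes from Handel and Mosher \cite{HM}.

\section{Desubstitution and basic estimates}\label{sec:identities}

\subsection{Moves}
A \textit{state} is a vector $\ell=(\ell_1,\ell_2,\ell_3)$ with positive, rationally independent entries. We write $S=\ell_1+\ell_2+\ell_3$. The letters $1$ and $3$ are the \textit{ends}, and $2$ is the \textit{middle}. A \textit{move} produces a substitution $\sigma$ and a new state $\ell'$ with $\ell=M_\sigma\ell'$. The two \textit{Cassaigne moves} are
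\begin{align*}
\mathsf C_1&:\quad \sigma=(1,\,31,\,2), &\ell'&=(\ell_1-\ell_3,\ \ell_3,\ \ell_2), &&\text{if }\ell_1>\ell_3;\\
\mathsf C_3&:\quad \sigma=(2,\,31,\,3), &\ell'&=(\ell_2,\ \ell_1,\ \ell_3-\ell_1), &&\text{if }\ell_3>\ell_1.
\end{align*}
The third move is always available. Let $a,a'$ be the nearest and second nearest integers to $\ell_1/\ell_2$, and let $b,b'$ be those for $\ell_3/\ell_2$. Set
\[
\mathsf J:\quad \sigma=(1^{a'}3^b2,\ 1^a3^b2,\ 1^a3^{b'}2),\quad \ell_1'=|\ell_1-a\ell_2|,\quad \ell_3'=|\ell_3-b\ell_2|,\quad S'=\ell_2.
\]
Repeating a Cassaigne move gives an Arnoux--Rauzy substitution:
\begin{align*}
\mathsf A_1=\mathsf C_1\mathsf C_1&:\quad \sigma=(1,\,21,\,31), &\ell'&=(\ell_1-\ell_2-\ell_3,\ \ell_2,\ \ell_3), &&\text{if }\ell_1>S/2;\\
\mathsf A_3=\mathsf C_3\mathsf C_3&:\quad \sigma=(31,\,32,\,3), &\ell'&=(\ell_1,\ \ell_2,\ \ell_3-\ell_1-\ell_2), &&\text{if }\ell_3>S/2.
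\end{align*}
The substitution of a sequence of moves is $\sigma_1\circ\sigma_2\circ\cdots$, where $\sigma_1$ belongs to the first move. Primes denote values after the moves under discussion.

A \textit{phase} is a single Cassaigne move, a single move $\mathsf J$, or a block of any number of moves $\mathsf A_1$ and $\mathsf A_3$. A sequence of moves is \textit{$K$-tame} if it consists of at most $K$ phases and uses $\mathsf J$ only at states with $\min(\ell_1,\ell_3)\leq K\ell_2$.

A state is \textit{normal} if $\max_i\ell_i\leq 2S/3$. Two phases always suffice to reach a normal state. Indeed, if $\ell_2>2S/3$, a Cassaigne move carries this entry to an end and decreases $S$. If, say, $\ell_1>2S/3$, we repeat $\mathsf A_1$ until this inequality fails, at which point $\ell_2+\ell_3<\ell_1\leq2(\ell_2+\ell_3)$.

Let $\pi_\ell(y)=y-\langle\one,y\rangle\ell/S$ be the projection along $\ell$ onto the plane $H=\one^\perp$. If $\ell=M\ell'$, then $\pi_\ell M=\pi_\ell M\pi_{\ell'}$, and so
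\begin{equation}\label{eq:chain}
\|\pi_\ell My\|\leq3\,\|\pi_{\ell'}y\|\,\max_i\|\pi_\ell Me_i\|.
\end{equation}
The \textit{cost} of a sequence of moves from $\ell$, with substitution $\sigma$, is the maximum of $\|\pi_\ell\ab(u)\|$ over all prefixes $u$ of the three words $\sigma(i)$.

\begin{lem}\label{lem:cost}
The cost of a $K$-tame sequence is bounded in terms of $K$ alone.
\end{lem}

\begin{proof}
By (\ref{eq:chain}) we have $\cost(\sigma\circ\tau)\leq\cost(\sigma)(1+3\cost(\tau))$, so it is enough to treat one phase. Note that $\|\pi_\ell e_i\|=(S-\ell_i)/S\leq1$. A Cassaigne move therefore costs at most $2$. For $\mathsf J$ with $\ell_3\leq K\ell_2$, we have $b+1\leq K+3/2$ and
\[
(a+1)\|\pi_\ell e_1\|\leq\Big(\frac{\ell_1}{\ell_2}+\frac32\Big)\frac{\ell_2+\ell_3}{S}\leq K+\frac52.
\]
The cost is thus at most $2K+5$. The case $\ell_1\leq K\ell_2$ is the same.

Now consider a block $\mathsf A_{a_1},\dots,\mathsf A_{a_k}$. Let $M_j$ be the matrix of its first $j$ moves, and put $v_j=M_{j-1}e_{a_j}$. These vectors are nonnegative, with second coordinate zero. Each $M_ke_i-e_i$ is a sum of distinct $v_j$, and $M_ke_2-e_2$ is the sum of all of them. By induction on $k$, a prefix of the image of $i$ has count vector $\delta M_ke_i+\sum_j\eta_jv_j$, with $\delta\in\{0,1\}$ and $\eta_j\in\{0,\pm1\}$. The cost is therefore at most $1+2\sum_j\|\pi_\ell v_j\|$.

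Since $\ell=M_k\ell'$ and $\ell_2'=\ell_2$, we have $\sum_j\langle\one,v_j\rangle\ell_2\leq S$. Put $g(y)=y_1(\ell_2+\ell_3)-y_3(\ell_1+\ell_2)$. If $\tilde\ell$ is the state after $j$ moves, induction gives $g(M_je_1)=\tilde\ell_2+\tilde\ell_3$ and $g(M_je_3)=-(\tilde\ell_1+\tilde\ell_2)$. So $|g(v_j)|$ is the amount by which the $j$th move lowers the total, and $\sum_j|g(v_j)|\leq S$. Finally,
\[
S\,(\pi_\ell v_j)_1=g(v_j)+(v_j)_3\,\ell_2,\qquad S\,(\pi_\ell v_j)_2=-\langle\one,v_j\rangle\ell_2.
\]
The coordinates of $\pi_\ell v_j$ add up to zero, so $\sum_j\|\pi_\ell v_j\|\leq3$.
\end{proof}

\subsection{Tracks and flips}
A \textit{track} is a finite directed graph with positive edge weights $w$, such that incoming and outgoing weight agree at each vertex. Each vertex must be a \textit{merge} (two edges in, one out) or a \textit{split} (one edge in, two out).

Let $\beta$ be an edge from a merge with incoming edges $i,i'$ to a split with outgoing edges $j,j'$. Suppose that $w_i<w_{j'}$. The \textit{flip forbidding $ij$} removes $\beta$ and its endpoints and inserts
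\begin{itemize}
\item a split with incoming edge $i'$ and outgoing edges $j,\beta'$;
\item a merge with incoming edges $i,\beta'$ and outgoing edge $j'$.
\end{itemize}
The new edge has weight $w_{\beta'}=w_{j'}-w_i=w_{i'}-w_j$. Here $i,i',j,j'$ are really half-edges, and two of them may belong to one edge.

Contracting $\beta$ in the old track, or $\beta'$ in the new one, gives the same graph $G^\circ$, with one vertex $v$ of valence four. This identifies the bi-infinite directed paths of the new track with those of the old track that never pass from $i$ to $j$. It also identifies the \textit{loops} of the two tracks. By a loop we mean a closed path without backtracking that may use edges in either direction. The number of times a loop uses an edge other than $\beta,\beta'$ is unchanged.

The track $G(\ell)$ of a state has two merges $m_1,m_2$ and two splits $s_1,s_2$. Its edges form a trunk
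\[
m_1\xrightarrow{\ \lambda\ }m_2\xrightarrow{\ \beta\ }s_1\xrightarrow{\ \rho\ }s_2
\]
together with $\eps_1:s_1\to m_1$, $\eps_2:s_2\to m_1$, and $\eps_3:s_2\to m_2$. The edge $\eps_i$ has weight $\ell_i$, so $\lambda,\beta,\rho$ have weights $\ell_1+\ell_2$, $S$, $\ell_2+\ell_3$. We read the letter $i$ on $\eps_i$. Since the trunk is a spanning tree, bi-infinite directed paths correspond to bi-infinite words, and loops correspond to nontrivial conjugacy classes of $F$.

\begin{lem}\label{lem:flips}
Each move is realized by a sequence of flips from $G(\ell)$ to $G(\ell')$, under which a word read in $G(\ell')$ becomes its image under $\sigma$ in $G(\ell)$. In particular, $\sigma$ is an automorphism of $F$.
\end{lem}

\begin{proof}
For $\mathsf C_1$, forbid $\eps_3\rho$. For $\mathsf C_3$, forbid $\lambda\eps_1$. The result is $G(\ell')$, and its edges $(\lambda,\beta,\rho;\eps_1,\eps_2,\eps_3)$ are, in terms of the old names,
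\begin{equation}\label{eq:rename}
(\eps_1,\lambda,\rho;\ \beta',\eps_3,\eps_2)\ \text{ for }\mathsf C_1,\qquad(\lambda,\rho,\eps_3;\ \eps_2,\eps_1,\beta')\ \text{ for }\mathsf C_3.
\end{equation}
The three directed cycles through the new edge $\beta$ read $1,31,2$ in the first case and $2,31,3$ in the second.

For $\mathsf J$, first forbid $\eps_3\eps_1$. This gives a cycle of weight $\ell_2$ that passes through a circuit $\lambda\eps_1$ reading $1$, then through a circuit $\rho\eps_3$ reading $3$, and then along $\eps_2$. Consider either circuit, and let $r$ be the weight of its returning edge.

If $r>\ell_2$, forbid passing directly from the entrance to the exit. The shape is unchanged, $r$ drops by $\ell_2$, and each passage reads one more turn. If $r<\ell_2$, forbid passing from the returning edge to itself. The circuit becomes two parallel edges of weights $r$ and $\ell_2-r$, the first of which reads one more turn than the second.

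In this way the first circuit becomes a pair of parallel edges $i,i'$ reading $1^{a'},1^a$, with $w_i=|\ell_1-a\ell_2|<\ell_2/2$. The second becomes a pair $j,j'$ reading $3^{b'},3^b$, with $w_j=|\ell_3-b\ell_2|<\ell_2/2$. Now forbid $ij$. The result is $G(\ell')$, with edges $(j',\eps_2,i';\,i,\beta',j)$, where $\beta'$ is the edge just created. Its three cycles read the words $\sigma(1),\sigma(2),\sigma(3)$.
\end{proof}

Reversing all edges and exchanging the letters $1$ and $3$ is a symmetry of this construction. It exchanges $\mathsf C_1$ with $\mathsf C_3$ and preserves $\mathsf J$.

\subsection{The weighted length}
Each time a loop passes through a vertex, it leaves one of the three half-edges there unused. Let $\Omega$ be the sum of the weights of these unused half-edges, over all passages. A \textit{multiloop} $\gamma$ is a finite formal combination of loops with positive real coefficients. We extend $\Omega$, and all counts below, linearly. A sequence of moves with substitution $\sigma$ carries $\gamma$ to $\sigma^{-1}\gamma$.

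\begin{lem}\label{lem:monotone}
The flip forbidding $ij$ lowers $\Omega$ by exactly $2w_j\,t(i,j')+2w_i\,t(i',j)$, where $t(x,y)$ is the number of passages between $x$ and $y$ through $\beta$, in either direction.
\end{lem}

\begin{proof}
Only passages through the vertex $v$ of $G^\circ$ are affected. They contribute as follows.
\[
\begin{array}{c|cccccc}
 & i,i' & j,j' & i,j & i',j' & i,j' & i',j\\ \hline
\text{before} & w_i+w_{i'} & w_j+w_{j'} & w_{i'}+w_{j'} & w_i+w_j & w_{i'}+w_j & w_{j'}+w_i\\
\text{after} & w_j+w_{j'} & w_i+w_{i'} & w_{i'}+w_{j'} & w_i+w_j & w_{i'}-w_j & w_{j'}-w_i
\end{array}
\]
Since $w_i+w_{i'}=w_j+w_{j'}$, only the last two columns change.
\end{proof}

In particular, no move increases $\Omega$. Applying the lemma to the first flip of each move gives
\begin{align}
\Omega-\Omega'&\geq2\min_i\ell_i\cdot\big(t(\eps_3,\eps_1)+t(\lambda,\rho)\big) &&\text{for a Cassaigne move},\label{eq:lossC}\\
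\Omega-\Omega'&\geq2\ell_1\,t(\eps_3,\rho)+2\ell_3\,t(\lambda,\eps_1) &&\text{for }\mathsf J.\label{eq:lossJ}
\end{align}

Let $\kappa_e$ be the number of times $\gamma$ uses the edge $e$ of $G(\ell)$. Thus $\kappa_i:=\kappa_{\eps_i}$ counts the letters $i^{\pm1}$ in the cyclically reduced words making up $\gamma$. Set
\[
N:=\sum_{i=1}^3\kappa_i\,(S-\ell_i).
\]

\begin{lem}\label{lem:compare}
On $G(\ell)$ we have $N\leq\Omega\leq8N$.
\end{lem}

\begin{proof}
Each use of $\eps_1$ contributes at least $\ell_2+\ell_3$ at $s_1$. Each use of $\eps_3$ contributes at least $\ell_1+\ell_2$ at $m_2$. Each use of $\eps_2$ contributes at least $\ell_1$ at $m_1$ and at least $\ell_3$ at $s_2$. No passage has been counted twice, so $N\leq\Omega$.

For the upper bound, cut each loop at the midpoints of the edges $\eps_i$. A piece from $\eps_i$ to $\eps_i$ goes once around the cycle reading $i$ and contributes $2(S-\ell_i)$. A piece from $\eps_i$ to $\eps_j$ with $i\neq j$ meets at most four vertices, so it contributes at most $4S\leq4(S-\ell_i)+4(S-\ell_j)$. Each use of $\eps_i$ belongs to two pieces.
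\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Both theorems rest on the following lemma, whose proof occupies \S\ref{sec:control}.

\begin{lem}[Control Lemma]\label{lem:control}
There are absolute constants $K$ and $c\in(0,1)$ with the following property. For every state and every multiloop, some $K$-tame sequence of moves ends at a normal state and satisfies $\Omega'\leq(1-c)\Omega$.
\end{lem}

The moves are allowed to depend on the multiloop. We therefore apply the lemma to a multiloop that remembers all earlier levels.

\begin{proof}[Proof of Theorem~\ref{thm:balance}]
\textit{Construction.} Put $\theta=1-c/2$ and $\ell^{(0)}=\ell$. Given a state $\ell^{(n)}$, write $S_n$ for its sum and $\pi_n$ for its projection. Let $\delta_n$ be the multiloop on $G(\ell^{(n)})$ consisting of
\[
1,\quad2,\quad3,\quad[1,2],\quad[1,3],\quad[2,3],
\]
each with coefficient $1/S_n$. These words have $15$ letters in all, so $\Omega(\delta_n)\leq120$.

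Start with $\Gamma_0=\delta_0$. Apply Lemma~\ref{lem:control} to $\ell^{(n)}$ and $\Gamma_n$ to obtain a substitution $\sigma_n$ and a normal state $\ell^{(n+1)}$, and set
\[
\Gamma_{n+1}=\theta^{-1}\cdot\sigma_n^{-1}\Gamma_n+\delta_{n+1}.
\]
Then $\Omega(\Gamma_{n+1})\leq\frac{1-c}{\theta}\,\Omega(\Gamma_n)+120$, so $\Omega(\Gamma_n)\leq B$ for an absolute constant $B$. The multiloop $\Gamma_m$ contains $\sigma_{[n,m)}^{-1}\delta_n$ with coefficient $\theta^{n-m}$. Hence, on $G(\ell^{(m)})$,
\begin{equation}\label{eq:decay}
N\big(\sigma_{[n,m)}^{-1}\delta_n\big)\leq B\theta^{m-n}\qquad(m\geq n).
\end{equation}

\textit{Balance.} Let $r_1,r_2,r_3$ be the rows of $M_{[n,m)}^{-1}$, so that $\langle r_k,\ell^{(n)}\rangle=\ell^{(m)}_k$. The entries of $r_k$ are the exponent sums of the letter $k$ in the words $\sigma_{[n,m)}^{-1}(p)$. Therefore $\|r_k\|\leq S_n\,\kappa_k(\sigma_{[n,m)}^{-1}\delta_n)$.

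For $\{i,j,k\}=\{1,2,3\}$ we have $M_{[n,m)}e_i=\pm r_j\times r_k$. We also have $S_n\pi_n(y)=\one\times(y\times\ell^{(n)})$ for all $y$. It follows that
\[
S_n\,\pi_nM_{[n,m)}e_i=\pm\one\times\big(\ell^{(m)}_jr_k-\ell^{(m)}_kr_j\big),
\]
and (\ref{eq:decay}) gives
\begin{equation}\label{eq:converge}
\|\pi_nM_{[n,m)}e_i\|\leq2B\theta^{m-n}.
\end{equation}
No nonzero integer vector lies in the kernel of $\pi_n$. So the columns of $M_{[n,m)}$ tend to infinity in the direction $\ell^{(n)}$, and the sequence is primitive.

A prefix of $\sigma_{[n,m)}(i)$ is a concatenation of words $\sigma_{[n,k)}(u_k)$, one for each $n\leq k<m$, where $u_k$ is a prefix of the image of a letter under $\sigma_k$. By Lemma~\ref{lem:cost}, $\|\pi_k\ab(u_k)\|$ is at most an absolute constant. Using (\ref{eq:chain}) and (\ref{eq:converge}), and summing a geometric series, we find an absolute constant $C_0$ such that
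\begin{equation}\label{eq:balance}
\|\pi_n\ab(u)\|\leq C_0\qquad\text{for every $n$ and every factor $u$ of }X_n.
\end{equation}
Thus each $X_n$ is $2C_0$-letter-balanced, and $X_0$ has letter frequencies $\ell$.

\textit{Complexity.} Regard $X_n$ as a set of bi-infinite directed paths in $G(\ell^{(n)})$. By Lemma~\ref{lem:flips}, these sets and their images in the intermediate tracks correspond to one another under the flips. Call a finite directed path $P$ \textit{strong} if there are two distinct edges $e$ and two distinct edges $e'$ such that all four paths $ePe'$ occur. We claim that $G(\ell^{(0)})$ has no strong path.

Consider a flip forbidding $ij$, and a strong path $P$ of the old track. Then $P\neq\beta$, so its image in $G^\circ$ is a nonempty strong path. If this image starts at $v$, its first edge is $j'$, because it can be preceded by $i$. Likewise, if it ends at $v$, its last edge is $i'$. It therefore lifts to a strong path of the new track, with $\beta'$ taking the place of $i'$ as a left extension, or of $j'$ as a right extension, where necessary. Distinct occurrences of $P$ give distinct occurrences of this lift.

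Suppose that $G(\ell^{(0)})$ has a strong path. By minimality it occurs twice in some word of $X_0$. Let $Z$ be the closed path from the start of the first occurrence to the start of the second. By the preceding paragraph, $Z$ corresponds to a nonempty closed directed path in every $G(\ell^{(n)})$. So $\ab(Z)$ is a nonempty sum of columns of $M_{[0,n)}$, for every $n$. This is impossible, because these columns tend to infinity.

For a factor $u$ of $X_0$ of length $n\geq1$, let $P_u$ be the directed path from $s_1$ to $s_1$ reading $u$. If $u$ has $k$ right extensions, then exactly $k-1$ of the paths $P_u$ and $P_u\rho$ can be continued in two ways. Suppose that two distinct words of length $n$ gave such paths ending at the same split. Their longest common final segment would then be strong. Hence $p(n+1)-p(n)\leq2$.

The reverse inequality is Tijdeman's \cite{Tijdeman}, and we recall the reason. The frequencies of the factors of length $n+1$, under an invariant measure, form a flow on the connected Rauzy graph of order $n$. The space of flows has a basis of $p(n+1)-p(n)+1$ rational vectors. The rational span of these frequencies contains $\ell_1,\ell_2,\ell_3$, so that number is at least $3$. Since $p(1)=3$, we get $p(n)=2n+1$.
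\end{proof}

To prove Theorem~\ref{thm:main}, we use the commutators in $\delta_0$. A word $u\in F$ spells a path in the lattice $\Z^3$, which we regard as a $1$-chain. An automorphism $\sigma$ acts on chains by a map $\sigma_*$, which sends the edge from $y$ to $y+e_i$ to the path spelled by $\sigma(i)$ from $M_\sigma y$. Write $|u|_{\mathrm{cyc}}$ for the length of the cyclic reduction of $u$.

\begin{lem}\label{lem:duality}
Let $\sigma$ be an automorphism of $F$, and let $Q$ be a unit square of $\Z^3$. The number of edges in the support of $\sigma_*\partial Q$ is at most
\[
L(\sigma):=\sum_{p<q}\big|\sigma^{-1}[p,q]\big|_{\mathrm{cyc}}.
\]
\end{lem}

\begin{proof}
We use Fox calculus \cite{Fox} over $\mathcal R=\Z[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]$. The chain spelled by $u$ from the origin is the vector $D(u)\in\mathcal R^3$ determined by $D(i)=e_i$ and $D(uu')=D(u)+x^{\ab(u)}D(u')$. With $\xi=(x_1-1,x_2-1,x_3-1)$, we have $\langle D(u),\xi\rangle=x^{\ab(u)}-1$. For $\{i,j,k\}=\{1,2,3\}$, we have $D([i,j])=\pm\xi\times e_k$.

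Let $\mathcal J$ be the matrix with columns $D(\sigma(i))$. Let a superscript $\sigma$ denote the ring automorphism $x^y\mapsto x^{M_\sigma y}$. Then
\[
D(\sigma u)=\mathcal J\,D(u)^\sigma\qquad\text{and}\qquad \mathcal J^{\mathsf T}\xi=\xi^\sigma.
\]
Taking $u=\sigma^{-1}(i)$ shows that $\mathcal J$ is invertible over $\mathcal R$, so $\det\mathcal J$ is a monomial up to sign. Moreover,
\[
D(\sigma[i,j])=\pm\mathcal J(\xi^\sigma\times e_k)=\pm\det\mathcal J\cdot\big(\xi\times\mathcal J^{-\mathsf T}e_k\big).
\]
For $\{p,q,l\}=\{1,2,3\}$, the $l$th coordinate of the last cross product is
\[
\langle e_l\times\xi,\ \mathcal J^{-\mathsf T}e_k\rangle=\pm\langle\mathcal J^{-1}D([p,q]),\ e_k\rangle=\pm\langle D(\sigma^{-1}[p,q]),\ e_k\rangle^\sigma.
\]
Conjugating a word with zero count vector multiplies its chain by a monomial. So this coordinate has at most $|\sigma^{-1}[p,q]|_{\mathrm{cyc}}$ terms. Now sum over $l$.
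\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha=(\alpha_1,\alpha_2)$ define a minimal translation. After reducing modulo $\Z^2$ and possibly applying the automorphism $-I$, we may assume that $\alpha_1,\alpha_2>0$ and $\alpha_1+\alpha_2<1$. Then $\ell=(1-\alpha_1-\alpha_2,\alpha_1,\alpha_2)$ is a state. The basis $e_1-e_2,\ e_1-e_3$ identifies $H$ with $\R^2$ and $H\cap\Z^3$ with $\Z^2$. Under this identification, each $t_i:=\pi_\ell e_i$ lies in $\alpha+\Z^2$. Take the sequence $(\sigma_n)$ constructed above. We show that $X_0$ is a natural coding.

By the Gottschalk--Hedlund theorem \cite{GH}, a continuous function with bounded Birkhoff sums on a minimal compact system is the coboundary of a continuous function. So (\ref{eq:balance}) gives continuous maps $\Phi_n:X_n\to H$ with
\[
\Phi_n(Tx)=\Phi_n(x)+\pi_ne_{x_0},\qquad\|\Phi_n\|\leq C_0.
\]
Put $\Phi=\Phi_0$. The map $\varphi=\Phi\bmod\Z^2$ intertwines $T$ with the translation, so it is onto. Let $E\subset\T^2$ be the set of points over which the pair $(\Phi(x),x_0)$ takes more than one value. Two values of $\Phi$ on one fiber differ by a lattice vector, so $E$ is closed. The main point is that $E$ has measure zero.

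Fix $z\in H$. To each $x\in X_0$ with $\varphi(x)=z\bmod\Z^2$, attach the lattice path spelled by $x$ with $y_0=\Phi(x)-z$. We call it a \textit{strand}. Its vertices satisfy $\langle\one,y_t\rangle=t$ and $\Phi(T^tx)=z+\pi_0y_t$. The \textit{time} of a lattice edge is the coordinate sum of its initial vertex. If all strands have the same edge at time $t$, then $z+t\alpha\notin E$.

Fix $n\geq1$, and write $\sigma=\sigma_{[0,n)}$ and $M=M_{[0,n)}$. The function $\Phi(\sigma x)-\pi_0M\Phi_n(x)$ is continuous and shift-invariant on $X_n$, so it equals a constant $c_n$. Since $M$ is unimodular, every strand has the form $\sigma_*V$, where $V$ is a lattice path spelled by a word of $X_n$. Each vertex $y$ of $V$ satisfies
\[
z+\pi_0My\in c_n+\pi_0M\,\Phi_n(X_n).
\]
Now $\pi_0M=\pi_0M\pi_n$, and $\pi_0M$ is an automorphism of $H$. So there is a point $z_n\in H$, independent of the strand, such that $\|\pi_ny-z_n\|\leq C_0$ for all these vertices.

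Take two such paths $V,V'$. For each $s\in\Z$, their vertices of coordinate sum $s$ are at distance at most $2C_0$; join them by a shortest lattice path. This cuts $V-V'$ into closed paths of bounded length, each of which bounds a $2$-chain in a box of bounded size. Thus $V-V'$ is a locally finite integer combination of boundaries of squares in the family
\[
\mathcal Q=\{\text{unit squares whose lowest corner $y$ satisfies }\|\pi_ny-z_n\|\leq C_1\},
\]
where $C_1$ is absolute. Consequently, all strands agree at time $t$, unless $t$ is the time of an edge in the support of $\sigma_*\partial Q$ for some $Q\in\mathcal Q$.

For each $s$, at most $C_2$ squares of $\mathcal Q$ have a lowest corner $y$ with coordinate sum $s$, where $C_2$ is absolute. For such a square, $y=s\ell^{(n)}/S_n+\pi_ny$. Since $\langle\one,M\ell^{(n)}\rangle=1$, the edges of $\sigma_*\partial Q$ have times $s/S_n+O_{n,z}(1)$. By Lemma~\ref{lem:duality}, the set $\{t\geq0:z+t\alpha\in E\}$ has upper density at most $C_2S_nL(\sigma)$. The state $\ell^{(n)}$ is normal and $S_0=1$, so (\ref{eq:decay}) gives
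\[
S_nL(\sigma)\leq3N(\sigma^{-1}\delta_0)\leq3B\theta^n.
\]
Letting $n\to\infty$, we see that every orbit visits $E$ with density zero. By the ergodic theorem, $E$ has measure zero.

Almost every orbit therefore avoids $E$. Over a point of such an orbit, every letter $x_t$ is determined, so the fiber is a single word. This proves (3).

The compact sets $R_i+k$ form a locally finite cover of the plane. A point that does not project into $E$ lies in exactly one of them, and hence in its interior. So the boundaries and overlaps of these sets project into $E$ and have measure zero. Finally, choose $x\in X_0$ such that the orbit of $\varphi(x)$ avoids $E$. By minimality, the points $\Phi(T^tx)$ with $x_t=i$ are dense in $R_i$, and they are interior points. This proves (2). Property (1) holds by construction, and the complexity is given by Theorem~\ref{thm:balance}.
\end{proof}

\section{Proof of the Control Lemma}\label{sec:control}

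\subsection{Outline}
Suppose that Lemma~\ref{lem:control} is false. For each integer $\nu\geq2$, choose a state and a multiloop for which it fails with $K=\nu$ and $c=1/\nu$. Scale the multiloop so that $\Omega=1$. From \S\ref{sec:end} on, all quantities depend on $\nu$, limits are taken as $\nu\to\infty$, and we pass to subsequences freely. We write $f\gtrsim g$ if $\liminf f/g>0$.

Call a sequence of states \textit{reachable} if it is obtained from the chosen one, along a subsequence, by $K$-tame sequences of moves with $K$ independent of $\nu$. The multiloops are carried along. Two more phases lead to a normal state without increasing $\Omega$. So at every reachable state,
\begin{equation}\label{eq:survive}
\Omega\to1,\qquad\text{and hence}\qquad\tfrac18-o(1)\leq N\leq1.
\end{equation}

A letter $i$ is \textit{big} if $\ell_i\gtrsim S$, and \textit{small} if $\ell_i/S\to0$. Along a subsequence each letter is one or the other, and at least one is big. In \S\ref{sec:estimates} we record three ways to reduce $\Omega$. In \S\ref{sec:end} we use them to show that the multiloop cannot concentrate on one end letter. In \S\ref{sec:grow} we deduce that the set of big letters must have two elements, and then three. In \S\ref{sec:all} we rule out this last case.

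\subsection{Three ways to lose length}\label{sec:estimates}
Inverting the substitutions shows that $\mathsf A_1$ does not increase $\kappa_2$ or $\kappa_3$, that $\mathsf A_3$ does not increase $\kappa_1$ or $\kappa_2$, and that
\begin{equation}\label{eq:countsC}
\kappa_1'\leq\kappa_1+\kappa_3,\qquad\kappa_2'\leq\kappa_3,\qquad\kappa_3'\leq\kappa_2\qquad\text{after }\mathsf C_1.
\end{equation}

\begin{lem}\label{lem:three}
The following hold for every state and every multiloop.
\begin{enumerate}
\item[(a)] The move $\mathsf J$ gives $\Omega'\leq24\big((\kappa_1+\kappa_3)\ell_2+\kappa_2S\big)$.
\item[(b)] If $\ell_1<\ell_3$, some $2$-tame sequence gives $\Omega'\leq32\big((\kappa_1+\kappa_2)\ell_3+\kappa_3S\big)$.
\item[(c)] If $K\geq4$ and $\min(\ell_1,\ell_3)\geq K\ell_2$, some $K$-tame sequence gives $\Omega'\leq64\,\Omega/K+32\,\kappa_2S$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $u_i=\sigma(i)$ for the new generators. We use the bound $\Omega'\leq8S'(\kappa_1'+\kappa_2'+\kappa_3')$. Since we count letters in cyclic words, we may conjugate the three old letters by a common element.

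(a) After conjugation by $1^a$, the old letters $1,3,2$ become
\[
(u_1u_2^{-1})^{\pm1},\qquad(u_3u_2^{-1})^{\pm1},\qquad(u_3u_2^{-1})^{\pm b}\,u_2\,(u_1u_2^{-1})^{\pm a}.
\]
So $\sum_i\kappa_i'\leq2\kappa_1+2\kappa_3+(2a+2b+1)\kappa_2$. Now use $S'=\ell_2$ and $(2a+2b+1)\ell_2\leq3S$.

(b) Apply $\mathsf C_3$, and then apply $\mathsf A_1$ as often as possible, namely $k=\lfloor\ell_2/\ell_3\rfloor$ times. Then $S'<2\ell_3$, and $\sigma$ sends the three letters to $2$, $31\cdot2^k$, and $3\cdot2^k$. After conjugation by $u_1^{-k}$, the old letters $1,2,3$ become $u_3^{-1}u_2$, $u_1$, $u_1^{-k}u_3$. So $\sum_i\kappa_i'\leq2\kappa_1+\kappa_2+(k+1)\kappa_3$. Now use $(k+1)\ell_3\leq S$.

(c) Apply moves $\mathsf A_1$ and $\mathsf A_3$ until either $\min(\ell_1,\ell_3)<K\ell_2$ or neither move is available. This happens eventually, since $\ell_2$ is fixed and each move lowers $S$ by at least $\ell_2$. None of $\Omega$, $\kappa_2$, $S$ increases, and we keep the symbol $\Omega$ for the initial value. At every state of the block with $\min(\ell_1,\ell_3)\geq K\ell_2$, Lemma~\ref{lem:compare} gives
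\begin{equation}\label{eq:ends}
(\kappa_1+\kappa_3)\ell_2\leq\Omega/K.
\end{equation}

Suppose that we stop for the first reason. By symmetry, assume that the last move was $\mathsf A_1$. It did not increase $\kappa_3$, so (\ref{eq:ends}) at the previous state gives $\kappa_3\ell_2\leq\Omega/K$. We still have $\ell_3\geq K\ell_2$, so $\kappa_1\ell_2\leq\Omega/K$ as well. Now $\mathsf J$ is allowed in a $K$-tame sequence, and (a) gives the result.

Otherwise (\ref{eq:ends}) holds at the last state, and $|\ell_1-\ell_3|<\ell_2$ there. By symmetry, assume that $\ell_1>\ell_3$. The move $\mathsf C_1$ leads to $(\ell_1-\ell_3,\ell_3,\ell_2)$, where (b) applies. With (\ref{eq:countsC}), it gives
\[
\Omega'\leq32\big((\kappa_1+2\kappa_3)\ell_2+\kappa_2S\big)\leq64\,\Omega/K+32\,\kappa_2S.
\]
We have used four phases in all.
\end{proof}

\subsection{When one end carries everything}\label{sec:end}

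\begin{claim}\label{claim:end}
No reachable state satisfies $(\kappa_2+\kappa_3)S\to0$. By symmetry, none satisfies $(\kappa_1+\kappa_2)S\to0$.
\end{claim}

\begin{proof}
Suppose that $(\kappa_2+\kappa_3)S\to0$. By (\ref{eq:survive}), we have $\kappa_1(\ell_2+\ell_3)\gtrsim1$ and $\kappa_1\ell_2\leq1$.

First assume that $\ell_3\gtrsim\ell_2$. If $\min(\ell_1,\ell_3)/\ell_2\to\infty$, then Lemma~\ref{lem:three}(c) with $K=128$ gives $\Omega'\leq1/2+o(1)$, contrary to (\ref{eq:survive}). So we may assume that this ratio is bounded, and then $\mathsf J$ leads to a reachable state. The cyclic words of the multiloop contain at least $\kappa_1-\kappa_2-\kappa_3$ occurrences of $11$ or its inverse. Each of these is counted by $t(\lambda,\eps_1)$. By (\ref{eq:lossJ}),
\[
\Omega-\Omega'\geq2\ell_3(\kappa_1-\kappa_2-\kappa_3)\gtrsim1,
\]
which again contradicts (\ref{eq:survive}).

Now assume that $\ell_3/\ell_2\to0$. If $\ell_1>\ell_3$, apply $\mathsf C_1$. By (\ref{eq:countsC}), the new state still satisfies $(\kappa_2'+\kappa_3')S'\to0$. It also has $\ell_3'/\ell_2'\to\infty$, so the previous paragraph applies. If $\ell_1<\ell_3$, then Lemma~\ref{lem:three}(b) gives $\Omega'\to0$, because $\kappa_1\ell_3\leq\ell_3/\ell_2\to0$.
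\end{proof}

\subsection{Growing the set of big letters}\label{sec:grow}

\begin{claim}\label{claim:two}
Every reachable state has at least two big letters.
\end{claim}

\begin{proof}
Suppose that two letters are small. If the big letter is the middle, a Cassaigne move gives a state whose only big letter is an end. By symmetry, we may assume that it is $1$. Then $N\leq1$ implies that $(\kappa_2+\kappa_3)S$ is bounded. Repeat $\mathsf A_1$ until the state is normal. This is a single phase, it does not increase $\kappa_2$ or $\kappa_3$, and it gives $S'\leq3(\ell_2+\ell_3)=o(S)$. So $(\kappa_2'+\kappa_3')S'\to0$, contrary to Claim~\ref{claim:end}.
\end{proof}

\begin{claim}\label{claim:three}
At every reachable state, all three letters are big.
\end{claim}

\begin{proof}
If an end is small, then the middle is small after a Cassaigne move. So suppose that the middle is small, and let $S_*$ be the current total. Then $\kappa_2S_*\leq1+o(1)$. Apply moves $\mathsf A_1$ and $\mathsf A_3$ until either $S\leq S_*/200$ or neither move is available. Each move keeps more than half of the total, so the middle is still small when we stop.

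If neither move is available, then $|\ell_1-\ell_3|<\ell_2$. A Cassaigne move then produces two small letters, contrary to Claim~\ref{claim:two}. We may therefore assume that $S\leq S_*/200$, so that $\kappa_2S\leq1/200+o(1)$. Both ends are big by Claim~\ref{claim:two}, and so Lemma~\ref{lem:three}(c) applies with $K=256$. It gives $\Omega'\leq1/4+32/200+o(1)$, contrary to (\ref{eq:survive}).
\end{proof}

\subsection{When every letter is big}\label{sec:all}
By Claim~\ref{claim:three}, both $\mathsf J$ and the available Cassaigne move take reachable states to reachable states. The four counts in (\ref{eq:lossC}) and (\ref{eq:lossJ}) add up to $\kappa_\beta$, and each is multiplied there by a weight $\gtrsim S$. It follows from (\ref{eq:survive}) that
\begin{equation}\label{eq:beta}
\kappa_\beta S\to0\qquad\text{at every reachable state.}
\end{equation}

Make two Cassaigne moves from the initial state. They lower $S$ by a factor of at most $4$. By symmetry, assume that the first is $\mathsf C_1$. By (\ref{eq:rename}), the edge playing the role of $\beta$ after the first move is the original $\lambda$. After the second move it is the original $\eps_1$ or the original $\rho$. So (\ref{eq:beta}) shows that, at the initial state, $\kappa_\beta$, $\kappa_\lambda$, and one of $\kappa_1,\kappa_\rho$ are $o(1/S)$.

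Loops do not backtrack, so the vertices $s_1$, $m_2$, $m_1$ give
\[
\kappa_1\leq\kappa_\beta+\kappa_\rho,\qquad\kappa_3\leq\kappa_\beta+\kappa_\lambda,\qquad\kappa_2\leq\kappa_1+\kappa_\lambda.
\]
Hence $\kappa_1,\kappa_2,\kappa_3$ are all $o(1/S)$, and $N\to0$. This contradicts (\ref{eq:survive}) and proves Lemma~\ref{lem:control}. \qed

\section{Further Questions}
In dimension $d$, the lower bound of \cite{BB} is $dn+1$. It is natural to ask whether every minimal translation of $\T^d$ attains it. Lemma~\ref{lem:monotone} holds for tracks of any rank. However, both Lemma~\ref{lem:duality} and the case analysis of \S\ref{sec:control} use the fact that there are three letters.

Our proof of the control lemma is by contradiction, and we have not computed the constant $C$ in Theorem~\ref{thm:balance}. It would be interesting to know its least possible value. One could also ask for a choice of moves that depends only on the current state. Such a rule would be a continued fraction algorithm producing a natural coding of complexity $2n+1$ at every rationally independent vector.

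\section{AI Usage Statement}
This paper was written by an AI system. The proofs use no computer calculations.

\begin{thebibliography}{99}

\bibitem{Andrieu} M.~Andrieu, \emph{Exceptional trajectories in the symbolic dynamics of multidimensional continued fraction algorithms}, Ph.D. thesis, Aix-Marseille Universit\'e, 2021.

\bibitem{AMST} P.~Arnoux, C.~Mauduit, I.~Shiokawa, and J.~Tamura, \emph{Complexity of sequences defined by billiard in the cube}, Bull. Soc. Math. France \textbf{122} (1994), 1--12.

\bibitem{AR} P.~Arnoux and G.~Rauzy, \emph{Repr\'esentation g\'eom\'etrique de suites de complexit\'e $2n+1$}, Bull. Soc. Math. France \textbf{119} (1991), 199--215.

\bibitem{AS} P.~Arnoux and \v S.~Starosta, \emph{The Rauzy gasket}, in Further Developments in Fractals and Related Fields, Birkh\"auser, 2013.

\bibitem{BB} N.~B\'edaride and J.-F.~Bertazzon, \emph{Minoration of the complexity function associated to a translation on the torus}, Monatsh. Math. \textbf{171} (2013).

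\bibitem{BCS} V.~Berth\'e, J.~Cassaigne, and W.~Steiner, \emph{Balance properties of Arnoux--Rauzy words}, Internat. J. Algebra Comput. \textbf{23} (2013), 689--703.

\bibitem{BD} V.~Berth\'e and V.~Delecroix, \emph{Beyond substitutive dynamical systems: $S$-adic expansions}, RIMS K\^oky\^uroku Bessatsu \textbf{B46} (2014), 81--123.

\bibitem{BST} V.~Berth\'e, W.~Steiner, and J.~M.~Thuswaldner, \emph{Multidimensional continued fractions and symbolic codings of toral translations}, J. Eur. Math. Soc. \textbf{25} (2023), 4997--5057.

\bibitem{Bowley} H.~Bowley, \emph{Uniform factor-balancedness in Arnoux--Rauzy words}, arXiv:2609.33919, 2026.

\bibitem{CFZ} J.~Cassaigne, S.~Ferenczi, and L.~Q.~Zamboni, \emph{Imbalances in Arnoux--Rauzy sequences}, Ann. Inst. Fourier \textbf{50} (2000), 1265--1276.

\bibitem{CLL} J.~Cassaigne, S.~Labb\'e, and J.~Leroy, \emph{Almost everywhere balanced sequences of complexity $2n+1$}, Mosc. J. Comb. Number Theory \textbf{11} (2022), 287--333.

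\bibitem{Ei} H.~Ei, \emph{Some properties of invertible substitutions of rank $d$, and higher dimensional substitutions}, Osaka J. Math. \textbf{40} (2003).

\bibitem{Fox} R.~H.~Fox, \emph{Free differential calculus. I}, Ann. of Math. \textbf{57} (1953), 547--560.

\bibitem{GLL} F.~Gheeraert, M.~Lejeune, and J.~Leroy, \emph{$S$-adic characterization of minimal ternary dendric shifts}, Ergodic Theory Dynam. Systems \textbf{42} (2022).

\bibitem{GH} W.~H.~Gottschalk and G.~A.~Hedlund, \emph{Topological Dynamics}, Amer. Math. Soc., 1955.

\bibitem{HM} M.~Handel and L.~Mosher, \emph{Parageometric outer automorphisms of free groups}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{MH} M.~Morse and G.~A.~Hedlund, \emph{Symbolic dynamics II. Sturmian trajectories}, Amer. J. Math. \textbf{62} (1940), 1--42.

\bibitem{PH} R.~C.~Penner and J.~L.~Harer, \emph{Combinatorics of Train Tracks}, Princeton University Press, 1992.

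\bibitem{PFN} N.~Pytheas Fogg and C.~No\^us, \emph{Symbolic coding of linear complexity for generic translations of the torus, using continued fractions}, arXiv:2005.12229, 2020.

\bibitem{Rauzy} G.~Rauzy, \emph{Nombres alg\'ebriques et substitutions}, Bull. Soc. Math. France \textbf{110} (1982), 147--178.

\bibitem{SAI} Y.~Sano, P.~Arnoux, and S.~Ito, \emph{Higher dimensional extensions of substitutions and their dual maps}, J. Anal. Math. \textbf{83} (2001).

\bibitem{Tijdeman} R.~Tijdeman, \emph{On the minimal complexity of infinite words}, Indag. Math. \textbf{10} (1999), 123--129.

\end{thebibliography}

\end{document}
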